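\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\DontPrintSemicolon

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ot}{\tilde O}
\newcommand{\eps}{\epsilon}

\title{Faster $2$-Approximate All-Pairs Shortest Paths in Weighted Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study All-Pairs Shortest Paths (APSP) with stretch $2$ in undirected graphs. For unweighted graphs, the algorithm of Dory, Forster, Kirkpatrick, Nazari, Vassilevska Williams, and de Vos [SODA 2024] now runs in $n^{2+o(1)}$ time, owing to recent progress on matrix multiplication. For weighted graphs, their $(2+\eps)$-approximation takes $\Ot(n^{3-r}+n^{\omega(r)})$ time for any $r\in[0,1]$. This is $O(n^{2.147})$ with current bounds, and it has remained the fastest known.

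We improve the weighted bound to $\Ot(n^{2+(1-r)/2}+n^{\omega(r)})$, which is $O(n^{2.106})$, for constant $\eps$ and polynomially bounded integer weights. We also give a combinatorial algorithm with stretch exactly $2$ that takes $\Ot(n^{7/3})$ time for arbitrary non-negative weights. For dense graphs the best combinatorial bound was $\Ot(n^{5/2})$, due to Cohen and Zwick [SODA 1997].

We do not reach quadratic time, but we isolate what is missing: any stretch below $7/3$ for weights in $\{1,2\}$ is as hard as stretch $2+\eps$ for polynomially bounded integer weights.

Both algorithms rest on a procedure that extends $n$ vectors of distance estimates along the edges of a graph of degree $K^2$, paying each edge at most three times. Apart from one distance product of inner dimension $\Ot(n/K^2)$, it uses $\Ot(nK)$ time per vector.
\end{abstract}

\tableofcontents

\section{Introduction}

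The All-Pairs Shortest Paths (APSP) problem asks for the distance $d(u,v)$ between every two vertices of a graph with $n$ vertices and $m$ edges. An \emph{$\alpha$-approximation}, or an algorithm of \emph{stretch} $\alpha$, returns estimates with $d(u,v)\le\delta(u,v)\le\alpha\, d(u,v)$. All graphs in this paper are undirected. Stretch $3$ can be achieved in $\Ot(n^2)$ time~\cite{CZ01,BK10}, whereas every stretch below $2$ is at least as hard as Boolean matrix multiplication~\cite{DHZ00}. Stretch $2$ is thus the smallest for which this reduction leaves room for a quadratic algorithm.

We write $\omega(r)$ for the exponent of multiplying an $n\times n^r$ matrix by an $n^r\times n$ matrix. As usual, we call an algorithm \emph{combinatorial} if it avoids fast matrix multiplication.

\paragraph{Unweighted graphs.}
Dory, Forster, Kirkpatrick, Nazari, Vassilevska Williams, and de Vos~\cite{DFK24} computed a $2$-approximation in $\Ot(n^{2.5-r}+n^{\omega(r)})$ time, for any $r\in[0,1]$. At the time this was $O(n^{2.032})$, a bound found independently by Saha and Ye~\cite{SY24}. Following OpenAI's proof that $\omega(1)\le 9/4$~\cite{Ope26}, it was shown that $\omega(1/2)=2$~\cite{Uzn26,ABZ26}. The running time of these algorithms is therefore $n^{2+o(1)}$, and their exponent is optimal.

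\paragraph{Weighted graphs.}
Here a polynomial gap remains. Kavitha~\cite{Kav12} obtained stretch $2+\eps$ in $\Ot(n^{2.25})$ time.\footnote{Running times quoted in the introduction are for constant $\eps$ and polynomially bounded integer weights, unless stated otherwise.} Dory et al.~\cite{DFK24} improved this to $\Ot(n^{3-r}+n^{\omega(r)})$. Their bound was $O(n^{2.214})$ and has become $O(n^{2.147})$ with the new values of $\omega(r)$. Very recently, Saggi and Sapir~\cite{SS26} achieved stretch exactly $2$ in $O(n^{2.172})$ time.

\begin{question}\label{q:quadratic}
Can $(2+\eps)$-approximate APSP in weighted graphs be computed in $n^{2+o(1)}$ time?
\end{question}

Among combinatorial algorithms, Cohen and Zwick~\cite{CZ01} gave stretch $2$ in $\Ot(n^{3/2}m^{1/2})$ time and stretch $7/3$ in $\Ot(n^{7/3})$ time. Baswana and Kavitha~\cite{BK10} improved the first bound to $\Ot(m\sqrt n+n^2)$. On dense graphs both stretch-$2$ algorithms need $\Ot(n^{5/2})$ time, which is still the best combinatorial bound listed in~\cite{SS26}. Dory et al.\ asked for progress on this bound.

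\begin{question}\label{q:comb}
Is there a combinatorial $2$-approximation for weighted APSP that is polynomially faster than $n^{5/2}$?
\end{question}

\subsection{Our Results}

We make progress on Question~\ref{q:quadratic} and answer Question~\ref{q:comb} affirmatively; see Table~\ref{tab:results}. The algorithms of Theorems~\ref{thm:alg} and~\ref{thm:comb} never err. Only their running times are random.

\paragraph{Weighted $(2+\eps)$-approximate APSP.}
Our main result halves the excess exponent $1-r$ in the bound of~\cite{DFK24}.

\begin{theorem}\label{thm:alg}
Let $r\in[0,1]$ and $\eps\in(0,1]$. In an undirected graph with non-negative integer weights at most $W$, $(2+\eps)$-approximate APSP can be computed by a randomized algorithm that, with high probability, takes time
\[
\Ot\bigl(n^{2+(1-r)/2}+n^{\omega(r)}(1/\eps)^{O(1)}\log W\bigr).
\]
With the current bounds on $\omega(r)$, this is $O(n^{2.106}(1/\eps)^{O(1)}\log W)$.
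\end{theorem}

The improvement does not depend on the recent advances in matrix multiplication. With the bounds of Le Gall and Urrutia~\cite{LU18} that were used in~\cite{DFK24}, the exponent drops from $2.214$ to $2.152$.

The stretch exceeds $2$ only for pairs whose shortest path has an edge of almost exactly half its length. For small weights this lets us remove the $\eps$.

\begin{corollary}\label{cor:small}
For non-negative integer weights at most $W$, $2$-approximate APSP can be computed in $O(n^{2.106}W^{O(1)})$ time with high probability.
\end{corollary}

\paragraph{Combinatorial $2$-approximate APSP.}
Without matrix multiplication, we obtain stretch $2$ within the time in which Cohen and Zwick obtained stretch $7/3$.

\begin{theorem}\label{thm:comb}
In an undirected graph with non-negative real weights, $2$-approximate APSP can be computed by a randomized combinatorial algorithm that, with high probability, takes $\Ot(n^{7/3})$ time. The weights are only added and compared.
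\end{theorem}

\begin{table}[t]
\centering
\begin{tabular}{|c|c|c|}
\hline
\multicolumn{3}{|c|}{Combinatorial}\\\hline
Reference & Time & Stretch\\\hline
\cite{CZ01} & $n^{3/2}m^{1/2}$ & $2$\\\hline
\cite{BK10} & $m\sqrt n+n^2$ & $2$\\\hline
\cite{CZ01} & $n^{7/3}$ & $7/3$\\\hline
\textbf{This work} & $n^{7/3}$ & $2$\\\hline
\end{tabular}
\quad
\begin{tabular}{|c|c|c|}
\hline
\multicolumn{3}{|c|}{With matrix multiplication}\\\hline
Reference & Time & Stretch\\\hline
\cite{Zwi02,BKW19} & $n^{2.25+o(1)}$ & $1+\eps$\\\hline
\cite{SS26} & $n^{2.172}$ & $2$\\\hline
\cite{DFK24} & $n^{2.147}$ & $2+\eps$\\\hline
\textbf{This work} & $n^{2.106}$ & $2+\eps$\\\hline
\end{tabular}
\caption{Approximate APSP in weighted graphs, up to polylogarithmic factors. All entries on the right use the current matrix multiplication bounds~\cite{Ope26,Uzn26,ABZ26}.}
\label{tab:results}
\end{table}

\paragraph{Weights $1$ and $2$ are the hardest case.}
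Question~\ref{q:quadratic} remains open. We show that it is equivalent to a special case that looks much easier.

\begin{theorem}\label{thm:red}
Suppose that, for some $\alpha<7/3$, $\alpha$-approximate APSP in $n$-vertex graphs with weights in $\{1,2\}$ can be computed in time $T(n)\ge n^2$. Then for $\eps\in(0,1]$ and every constant $\eta>0$, $(2+\eps)$-approximate APSP with non-negative integer weights at most $W$ can be computed, with high probability, in time
\[
O\bigl(T(3n)\,\eps^{-2}\log^2(nW)+n^{2+\eta}(1/\eps)^{O(1)}\log W\bigr).
\]
\end{theorem}

In particular, the optimal exponent of $\alpha$-approximate APSP is the same for all constants $\alpha\in(2,7/3)$. It is also the same for weights in $\{1,2\}$ as for polynomially bounded integer weights.

\subsection{Technical Overview}

\paragraph{One heavy edge.}
Let $\pi$ be a shortest path of length $d$ from $u$ to $v$. Suppose first that no edge of $\pi$ is longer than $d/2$. Then the approach of~\cite{DFK24} for unweighted graphs applies. Either $\pi$ passes close to a small hitting set, and a detour through that set costs at most $d$, or $\pi$ lies in a sparse graph, on which we run the algorithm of~\cite{BK10}.

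Suppose instead that $\pi$ consists of a piece of length $a$, an edge of weight $w>d/2$, and a piece of length $b$. We cannot afford to pay for the heavy edge three times. We can afford to do so for both outer pieces, since $3a+w+3b<2d$. Moreover, unless $\pi$ passes close to the hitting set, each outer piece is a single edge in an auxiliary graph $B$ of maximum degree $K^2$, where $K$ is a parameter. Our task is thus to start from the adjacency matrix and append one edge of $B$ at each end, where an appended edge may be charged up to three times its weight.

\paragraph{The core problem.}
Ignoring weights, the task is as follows. We are given $n$ vertex sets in $B$. For each set $X$ we must output a set that contains all neighbors of $X$ and lies within three hops of $X$. If the degrees are about $\beta$, earlier algorithms in effect choose between two options. They scan the edges at $X$, at a total cost of $n^2\beta$, or they multiply matrices with one dimension $n/\beta$. A budget of $n^2K$ for scanning therefore leads to dimension $n/K$. We reach dimension $n/K^2$ with the same budget.

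\paragraph{Hubs.}
Sample $n/K^2$ \emph{hubs}. With one matrix product we find, for every $X$, all vertices within three hops of a hub \emph{that belongs to $X$}. This takes care of every $y\in X$ that has such a hub within two hops. Each remaining $y\in X$ has only $\Ot(K^2)$ members of $X$ within two hops, since otherwise one of them would have been sampled.

\paragraph{Counting wedges.}
We would like to scan the edges at the remaining vertices. Those of degree at most $K$ are cheap, so suppose that the others have $e$ edges in total. There are then at most $e/K$ of them, and only $\Ot(eK)$ pairs of them have a common neighbor. On the other hand, by convexity, the $e$ edges form about $e^2/n$ or more \emph{wedges}, that is, pairs of edges leading to the same vertex. If $B$ has no $4$-cycles, each pair of vertices accounts for at most one wedge. Hence $e=\Ot(nK)$, as desired.

\paragraph{Relays.}
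The count survives if every pair of vertices shares at most a $1/K$ fraction of their neighbors. We enforce a version of this in advance. For each $y$, we greedily list vertices that share many neighbors with $y$. We remove an edge $(y,v)$ once $K$ listed vertices are adjacent to $v$. A sample of $\Ot(n/K)$ \emph{relays} then replaces every removed edge by a three-hop walk from $y$ to a listed relay and on to $v$. Each $y$ lists only $\Ot(K)$ relays, and all relays together have $\Ot(nK)$ edges. These walks can therefore be processed within the budget.

\paragraph{Weights.}
Rounding the weights would cost a factor $1+\eps$. To obtain stretch exactly $2$, we let each $y$ scan only the edges below a threshold that depends on the current row of estimates. The greedy step is run on $O(\log n)$ nested sets of light edges, so that one of them fits any threshold.

\subsection{Additional Related Work}

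\paragraph{Unweighted graphs.}
The fastest combinatorial $2$-approximations take $\Ot(n^{9/4})$ time~\cite{Rod23,DFK24}. Gupta~\cite{Gup25} achieved $\Ot(n^2)$ time for pairs at distance $\Omega(\log\log n)$. Gupta and Shandilya~\cite{GS26} lowered this threshold to a constant, using matrix multiplication. They too distinguish between small sets of nearby vertices, which they enumerate, and large ones, which they hit by sampling.

\paragraph{Stretch between $2$ and $3$.}
Trade-offs for weighted graphs appear in~\cite{CZ01,BK10,Kav12,AR21,RS25}. Guarantees in terms of the heaviest edges of a path are studied in~\cite{CZ01,BK10,RS25,SS26}.

\paragraph{Origins of the tools.}
Detours through a hitting set go back to Aingworth, Chekuri, Indyk, and Motwani~\cite{ACIM99}. Our first two cases in Section~\ref{sec:apsp} are a weighted form of the argument in~\cite{DFK24}. The bound in Lemma~\ref{lem:bunch} is the sampling argument that Thorup and Zwick~\cite{TZ05} use for bunches. Counting wedges is the method of K\H{o}v\'ari, S\'os, and Tur\'an~\cite{KST54}, and our preprocessing is a form of greedy set multicover. The layered graph in Section~\ref{sec:red} is in the spirit of the reduction of~\cite{DHZ00}. To our knowledge, their combination in Theorem~\ref{thm:ext} is new.

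\subsection{Discussion}

The main open problem is still Question~\ref{q:quadratic}. Our analysis meets its limit when $B$ has degree slightly above $K$ and no short cycles. Two-hop neighborhoods then have only about $K^2$ vertices, so a much sparser set of hubs misses them. By Theorem~\ref{thm:red}, any better exponent for weights in $\{1,2\}$ would carry over to general integer weights.

We also leave open whether the $\eps$ in Theorem~\ref{thm:alg} can be removed for large weights, where~\cite{SS26} remains the fastest algorithm with stretch exactly $2$. Our bounds do not decrease with $m$, so the density-sensitive algorithms of~\cite{BK10,DFK24} remain faster on sparser graphs. Finally, we do not improve the running times for unweighted graphs.

\section{Preliminaries}\label{sec:prelim}

The input graph is $G=(V,E)$, with weights $w$ and distances $d$. We contract all edges of weight zero, so weights are positive. For integer weights we assume $W\ge2$. An event holds \emph{with high probability} (w.h.p.) if it fails with probability at most $n^{-c}$, for a constant $c$ of our choice. The notation $\Ot$ hides factors polylogarithmic in $n$. Since $\omega(r)$ is an infimum, $n^{\omega(r)}$ in a running time stands for $n^{\omega(r)+\eta}$. Here $\eta>0$ is an arbitrarily small constant, on which the exponent of $1/\eps$ may depend.

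\paragraph{Matrix multiplication and shortest paths.}
The \emph{distance product} of matrices $M$ and $M'$ is given by $(M\star M')(i,j)=\min_k\{M(i,k)+M'(k,j)\}$. A \emph{$(1+\eps)$-approximation} of a matrix $C$ is a matrix $\tilde C$ with $C\le\tilde C\le(1+\eps)C$ entrywise. If $C$ has integer entries, we round $\tilde C$ down, which preserves this property. We use the following four results. The second and third are in the form stated in~\cite[Section~2]{DFK24}.

\begin{theorem}[\cite{Uzn26}, {\cite[Theorem~1.2]{ABZ26}}]\label{thm:omega}
We have $\omega(r)=2$ for $0\le r\le1/2$, and $\omega(r)\le1+r+\frac1{4r}$ for $r\ge1/2$.
\end{theorem}

\begin{theorem}[\cite{Zwi02}]\label{thm:zwick}
For an $n\times n^r$ matrix and an $n^r\times n$ matrix with entries in $\{0,\dots,W\}\cup\{\infty\}$, a $(1+\eps)$-approximation of the distance product can be computed deterministically in $\Ot(n^{\omega(r)}\eps^{-1}\log W)$ time.
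\end{theorem}

\begin{theorem}[\cite{EN22}]\label{thm:en}
In an undirected graph with integer weights at most $W$, $(1+\eps)$-approximate distances from $O(n^r)$ given sources to all vertices can be computed deterministically in time $\Ot(m^{1+o(1)}+n^{\omega(r)}(1/\eps)^{O(1)}\log W)$.
\end{theorem}

\begin{theorem}[\cite{BK10}]\label{thm:bk}
In an undirected graph with non-negative weights, $2$-approximate APSP can be computed combinatorially, using additions and comparisons of weights. The output is always correct, and the time is $\Ot(m\sqrt n+n^2)$ w.h.p.
\end{theorem}

Theorems~\ref{thm:zwick} and~\ref{thm:en} also apply with $\Ot(n^r)$ in place of $n^r$, by splitting the input into polylogarithmically many parts.

\subsection{Short Pairs}

Fix an integer $1\le Q\le n$. Let $\rho(v)$ be the $Q$-th smallest of the $n$ distances from $v$, which may be infinite. Two distinct vertices $y,v$ form a \emph{short pair} if
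\[
d(y,v)<\min\{\rho(y),\rho(v)\}.
\]
The \emph{graph of short pairs} $B$ has vertex set $V$ and an edge of weight $d(y,v)$ for each short pair. Its maximum degree is less than $Q$, and its distances satisfy $d_B\ge d$.

\begin{lemma}\label{lem:short}
In $\Ot(m+nQ^2)$ time, we can compute $B$ and a set $S\subseteq V$ of size $\Ot(n/Q)$ such that $d(v,S)\le\rho(v)$ for all $v\in V$.
\end{lemma}

\begin{proof}
From each vertex $v$, run Dijkstra's algorithm until $Q$ vertices are settled or no more are reachable. Relax only the $Q$ lightest edges of each settled vertex. This is correct: while fewer than $Q$ vertices are settled, any settled vertex with an unsettled neighbor has a lightest edge to such a neighbor among those $Q$ edges. Each run takes $\Ot(Q^2)$ time. It yields $\rho(v)$ and all vertices at distance less than $\rho(v)$, with their distances. This determines $B$.

For each $v$ with $\rho(v)<\infty$, we also obtain $Q$ vertices within distance $\rho(v)$. Let $S$ be a greedy hitting set for these sets. It has size $O((n/Q)\log n)$ and is found in $\Ot(nQ)$ time.
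\end{proof}

\section{Extending Estimates along a Sparse Graph}\label{sec:ext}

In this section, $B$ is any undirected graph on an $n$-element set $V$. We denote its non-negative edge weights by $\ell(y,v)$, its distances by $d_B$, and the set of neighbors of $y$ by $\Gamma(y)$.

\begin{definition}\label{def:ext}
Let $F$ be a $V\times V$ matrix with entries in $[0,\infty]$, and let $\gamma\ge1$. A matrix $F'$ is a \emph{$\gamma$-extension of $F$ along $B$} if the following hold for all $z,v\in V$.
\begin{itemize}
\item[(E1)] $F'(z,v)\ge\min_{y\in V}\{F(z,y)+d_B(y,v)\}$.
\item[(E2)] $F'(z,v)\le F(z,v)$, and $F'(z,v)\le\gamma\,\bigl(F(z,y)+3\ell(y,v)\bigr)$ for every $y\in\Gamma(v)$.
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:ext}
Let $K\le n^{1/3}$ be a power of two, let $B$ have maximum degree at most $K^2$, and let $\eps\ge0$. Given $F$, a randomized algorithm computes a $(1+\eps)^2$-extension of $F$ along $B$. The output is always correct. With high probability, the algorithm uses $\Ot(n^2K)$ time and one $(1+\eps)$-approximate distance product of inner dimension $\Ot(n/K^2)$.
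\end{theorem}

Section~\ref{sec:sparsify} describes a preprocessing of $B$ that does not depend on $F$. Section~\ref{sec:extalg} gives the algorithm and its analysis.

\subsection{Sparsifying the Neighborhoods}\label{sec:sparsify}

We view each edge of $B$ as two opposite arcs. A vertex $s\ne y$ \emph{covers} the arc $(y,v)$ if $s\in\Gamma(v)$ and $\ell(s,v)\le\ell(y,v)$. In this case the walk $y,v,s,v$ shows that
\begin{equation}\label{eq:cover}
d_B(y,s)+\ell(s,v)\le3\ell(y,v).
\end{equation}

Sort each $\Gamma(y)$ by increasing $\ell(y,\cdot)$, breaking ties in a fixed way. Subsets of $\Gamma(y)$ inherit this order. Algorithm~\ref{alg:sparsify} computes, for each \emph{level} $t\in\{K^2,K^2/2,\dots,K\}$, a set $R_t(y)\subseteq\Gamma(y)$ of at most $t$ remaining neighbors. For $t>K$ it also computes a list $L_t(y)$. We put $L(y)=\bigcup_{t>K}L_t(y)$, and we call an arc $(y,v)$ \emph{well covered} if at least $K$ members of $L(y)$ cover it.

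\begin{algorithm}[ht]
\caption{Sparsifying the neighborhood of a vertex $y$}\label{alg:sparsify}
$X_{K^2}(y)\gets\Gamma(y)$\;
\For{$t=K^2,K^2/2,\dots,2K$}{
  $R\gets X_t(y)$ and $L_t(y)\gets\emptyset$\;
  \ForEach{vertex $s$ that covers some arc $(y,v)$ with $v\in X_t(y)$}{
    \If{$s$ covers at least $t/K$ arcs $(y,v)$ with $v\in R$}{
      Add $s$ to $L_t(y)$\;
      Remove from $R$ every $v$ for which $K$ members of $L_t(y)$ cover $(y,v)$\;
    }
  }
  $R_t(y)\gets R$\;
  $X_{t/2}(y)\gets$ the first $t/2$ elements of $R_t(y)$, or all of them if there are fewer\;
}
$R_K(y)\gets X_K(y)$\;
\end{algorithm}

\begin{lemma}\label{lem:sparsify}
Algorithm~\ref{alg:sparsify} takes $\Ot(K^4)$ time. For every level $t>K$, the following hold.
\begin{itemize}
\item[(a)] $|L_t(y)|\le K^2$.
\item[(b)] If $v\in X_t(y)\setminus R_t(y)$, then $(y,v)$ is well covered.
\item[(c)] If $v\in R_t(y)$, then fewer than $K$ members of $L_t(y)$ cover $(y,v)$.
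\item[(d)] Each $s\notin L_t(y)$ covers fewer than $t/K$ arcs $(y,v)$ with $v\in R_t(y)$.
\end{itemize}
\end{lemma}

\begin{proof}
When $s$ is added to $L_t(y)$, give one token to every $v\in R$ such that $s$ covers $(y,v)$. Each addition hands out at least $t/K$ tokens. Each of the at most $t$ elements of $X_t(y)$ leaves $R$ on receiving its $K$-th token. Hence $|L_t(y)|\cdot t/K\le tK$, which is (a). Parts (b) and (c) restate the removal rule. Part (d) holds because $R$ only shrinks, so a vertex that fails the test would also fail it later.

For the running time, list all pairs $(s,v)$ such that $v\in X_t(y)$ and $s$ covers $(y,v)$. There are at most $tK^2$ of them, and they are found by scanning $\Gamma(v)$ for each $v\in X_t(y)$. Each pair is handled a constant number of times in evaluating the tests and counting the tokens. The sum over all levels is $O(K^4)$.
\end{proof}

The extension algorithm will need to process all arcs at $y$ below a threshold. The next lemma selects the level that fits this threshold.

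\begin{lemma}\label{lem:prefix}
Let $I$ be an initial segment of $\Gamma(y)$, specified by its length. In $\Ot(1)$ time we can find a level $t$ and the initial segment $A=R_t(y)\cap I$ of $R_t(y)$ such that
\begin{itemize}
\item[(i)] $(y,v)$ is well covered for every $v\in I\setminus A$, and
\item[(ii)] $t=K$ or $|A|>t/2$.
\end{itemize}
\end{lemma}

\begin{proof}
Start with $t=K^2$, and halve $t$ as long as $t>K$ and $|R_t(y)\cap I|\le t/2$. Each test is a binary search. The final level satisfies (ii).

For (i), we maintain that $(y,v)$ is well covered for all $v\in I\setminus X_t(y)$. This is vacuous for $t=K^2$. Whenever it holds, Lemma~\ref{lem:sparsify}(b) extends it to all $v\in I\setminus R_t(y)$; for $t=K$ there is nothing to extend. If we halve $t$, then $R_t(y)\cap I$ is an initial segment of $R_t(y)$ with at most $t/2$ elements. It is therefore contained in $X_{t/2}(y)$. Thus $I\setminus X_{t/2}(y)\subseteq I\setminus R_t(y)$, and the invariant is preserved.
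\end{proof}

\begin{lemma}\label{lem:relays}
We can compute a set $P\subseteq V$ of \emph{relays} such that every well covered arc $(y,v)$ is covered by a member of $L(y)\cap P$. With high probability, this takes $\Ot(nK^4)$ time, $|P|=\Ot(n/K)$, and $|L(y)\cap P|=\Ot(K)$ for all $y$.
\end{lemma}

\begin{proof}
Include each vertex in $P$ independently with probability $\min\{1,(c\ln n)/K\}$, for a large constant $c$. A fixed set of $K$ vertices is missed with probability at most $n^{-c}$. There are fewer than $n^2$ arcs, so the covering property holds w.h.p. We check it in $\Ot(nK^4)$ time by scanning $\Gamma(v)$ for each arc $(y,v)$, and we resample if it fails. The size bounds follow from Chernoff bounds, since $|L(y)|=\Ot(K^2)$ by Lemma~\ref{lem:sparsify}(a).
\end{proof}

\subsection{The Extension Algorithm}\label{sec:extalg}

\paragraph{Algorithm.}
We sample a set $H$ of \emph{hubs}, independently of $F$, and approximate the matrix
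\[
C(z,v)=\min_{h\in H}\{F(z,h)+d_B(h,v)\}.
\]
We then treat each row separately. An arc is either too long to improve on the hubs, or it is scanned directly, or it is replaced by a walk through a relay. The details are in Algorithm~\ref{alg:ext}, where an \emph{update} replaces an entry if the new value is smaller.

\begin{algorithm}[ht]
\caption{Extending $F$ along $B$}\label{alg:ext}
Run Algorithm~\ref{alg:sparsify} for every vertex, and compute $P$ by Lemma~\ref{lem:relays}\;
Include each vertex in $H$ independently with probability $1/K^2$\;
Run Dijkstra's algorithm in $B$ from every vertex of $P\cup H$\;
Compute a $(1+\eps)$-approximation $\tilde C$ of $C$\;
\ForEach{$z\in V$}{
  $F'(z,v)\gets\min\{F(z,v),\tilde C(z,v)\}$ for all $v\in V$\;
  \ForEach{$y\in V$}{
    $I(y)\gets\{v\in\Gamma(y):(1+\eps)(F(z,y)+2\ell(y,v))<\tilde C(z,y)\}$\;
    Apply Lemma~\ref{lem:prefix} to $I(y)$, obtaining a level $t(y)$ and a set $A(y)$\;
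    Update $F'(z,v)$ with $F(z,y)+\ell(y,v)$ for all $v\in A(y)$\;
  }
  \ForEach{$s\in P$}{
    $g(s)\gets\min\{F(z,y)+d_B(y,s):y\in V,\ s\in L(y)\}$\;
    Update $F'(z,v)$ with $g(s)+\ell(s,v)$ for all $v\in\Gamma(s)$\;
  }
}
\Return{$F'$}
\end{algorithm}

The set $I(y)$ is an initial segment of $\Gamma(y)$. We find its length by binary search and never list it.

\paragraph{Correctness.}
Every value assigned to $F'(z,v)$ is at least $F(z,y)+d_B(y,v)$ for some $y$. This gives (E1). The initialization ensures $F'\le F$. For the rest of (E2), fix $z$ and an arc $(y,v)$, and let $b=\ell(y,v)$. There are three cases.
\begin{itemize}
\item If $v\notin I(y)$, then
\[
C(z,v)\le C(z,y)+b\le\tilde C(z,y)+b\le(1+\eps)(F(z,y)+3b).
\]
Hence $F'(z,v)\le\tilde C(z,v)\le(1+\eps)^2(F(z,y)+3b)$.
\item If $v\in A(y)$, then $F'(z,v)\le F(z,y)+b$.
\item If $v\in I(y)\setminus A(y)$, then $(y,v)$ is well covered by Lemma~\ref{lem:prefix}(i). Some $s\in L(y)\cap P$ therefore covers it. By~\eqref{eq:cover},
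\[
F'(z,v)\le F(z,y)+d_B(y,s)+\ell(s,v)\le F(z,y)+3b.
\]
\end{itemize}

\paragraph{Running time.}
The main task is to bound the total size of the sets $A(y)$. For $z,y\in V$, define
\[
D_z(y)=\{y'\in V:F(z,y')+d_B(y',y)<C(z,y)\}.
\]
These sets are used only in the analysis. Let $\Lambda=\lceil cK^2\ln n\rceil$ for a large constant $c$.

\begin{lemma}\label{lem:bunch}
With high probability, $|D_z(y)|\le\Lambda$ for all $z,y\in V$.
\end{lemma}

\begin{proof}
Fix $z$ and $y$, and order the vertices $y'$ by $F(z,y')+d_B(y',y)$. This order does not depend on $H$. The set $D_z(y)$ is an initial segment of it, and contains no hub by the definition of $C$. If $|D_z(y)|>\Lambda$, then none of the first $\Lambda$ vertices was sampled. This has probability at most $(1-1/K^2)^\Lambda\le n^{-c}$. A union bound over the $n^2$ pairs completes the proof.
\end{proof}

\begin{lemma}\label{lem:meet}
In the iteration for row $z$, let $y\ne y'$ satisfy $A(y)\cap A(y')\ne\emptyset$. Then $y'\in D_z(y)$ or $y\in D_z(y')$.
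\end{lemma}

\begin{proof}
Take $v\in A(y)\cap A(y')$. By symmetry, assume that $F(z,y')+\ell(y',v)\le F(z,y)+\ell(y,v)$. Since $v\in I(y)$, we have
\begin{align*}
F(z,y')+d_B(y',y)&\le F(z,y')+\ell(y',v)+\ell(y,v)\\
&\le F(z,y)+2\ell(y,v)<\frac{\tilde C(z,y)}{1+\eps}\le C(z,y).\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:wedges}
If the event of Lemma~\ref{lem:bunch} holds, then $\sum_{y\in V}|A(y)|=O(nK\log^2n)$ in every row $z$.
\end{lemma}

\begin{proof}
Vertices with $t(y)=K$ contribute at most $nK$. Fix a level $t>K$ for which $Y=\{y:t(y)=t\}$ is non-empty, and let $e=\sum_{y\in Y}|A(y)|$. By Lemma~\ref{lem:prefix}(ii), we have $|Y|\,t<2e$.

A \emph{wedge} is an unordered pair of distinct vertices $y,y'\in Y$ together with a vertex $v\in A(y)\cap A(y')$. Let $a_v$ be the number of $y\in Y$ with $v\in A(y)$. Then $\sum_va_v=e$. By the Cauchy--Schwarz inequality, the number of wedges is
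\begin{equation}\label{eq:lower}
\sum_{v\in V}\binom{a_v}{2}\ge\frac12\Bigl(\frac{e^2}{n}-e\Bigr).
\end{equation}

For an upper bound, name the two vertices of each wedge so that $\ell(y',v)\le\ell(y,v)$. Then $y'$ covers $(y,v)$, and $v\in A(y)\subseteq R_t(y)$. We distinguish two kinds of wedges.
\begin{itemize}
\item Wedges with $y'\in L_t(y)$. There are $e$ choices for $(y,v)$. By Lemma~\ref{lem:sparsify}(c), each allows at most $K-1$ choices for $y'$. This gives at most $e(K-1)$ wedges.
\item Wedges with $y'\notin L_t(y)$. By Lemma~\ref{lem:meet}, at most $|Y|\Lambda$ unordered pairs occur in any wedge. So there are at most $2|Y|\Lambda$ choices for $(y,y')$. By Lemma~\ref{lem:sparsify}(d), each allows fewer than $t/K$ choices for $v$. This gives at most $2|Y|\Lambda t/K\le4e\Lambda/K$ wedges.
\end{itemize}
Comparing with~\eqref{eq:lower} and dividing by $e/2$, we obtain
\[
\frac en\le1+2(K-1)+\frac{8\Lambda}{K}=O(K\log n).
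\]
The lemma follows by summing over the $O(\log n)$ levels.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
Correctness was shown above. The following bounds hold w.h.p. Sparsification and the choice of relays take $\Ot(nK^4)$ time, which is $\Ot(n^2K)$ because $K\le n^{1/3}$. We have $|P|=\Ot(n/K)$ and $|H|=\Ot(n/K^2)$, and $B$ has at most $nK^2$ edges. All runs of Dijkstra's algorithm thus take $\Ot(n^2K)$ time. The matrix $C$ is a distance product of inner dimension $|H|$.

In each row, finding the sets $A(y)$ takes $\Ot(n)$ time, and scanning them takes $\Ot(nK)$ time by Lemma~\ref{lem:wedges}. We compute all values $g(s)$ by going through the lists $L(y)\cap P$, whose total size is $\Ot(nK)$. The updates from the relays take $O(|P|K^2)=\Ot(nK)$ time. The $n$ rows therefore take $\Ot(n^2K)$ time in total.
\end{proof}

\section{Approximate APSP Algorithms for Weighted Graphs}\label{sec:apsp}

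Our three theorems are instances of one procedure, Algorithm~\ref{alg:main}. They differ in the choice of $Q$ and in how the products and extensions are computed.

\begin{algorithm}[ht]
\caption{Approximate APSP with parameters $Q$ and $\eps\ge0$}\label{alg:main}
Compute the graph of short pairs $B$ and the set $S$ by Lemma~\ref{lem:short}\;
Compute an $S\times V$ matrix $M$ of $(1+\eps)$-approximate distances in $G$\;
$\delta_1\gets$ a $(1+\eps)$-approximation of $M^{\mathsf T}\star M$\;
$\delta_2\gets$ a $2$-approximation of APSP in $B$, by Theorem~\ref{thm:bk}\;
$F_0\gets$ the weighted adjacency matrix of $G$, with $0$ on the diagonal and $\infty$ for non-edges\;
$F_1\gets$ a $(1+\eps)^2$-extension of $F_0$ along $B$\;
$F_2\gets$ a $(1+\eps)^2$-extension of $F_1^{\mathsf T}$ along $B$\;
\Return{$\delta(u,v)=\min\{\delta_1(u,v),\delta_2(u,v),F_2(v,u)\}$ for all $u,v\in V$}
\end{algorithm}

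\begin{lemma}\label{lem:main}
Algorithm~\ref{alg:main} returns $\delta\ge d$ and $\delta(u,u)=0$. Let $\pi$ be a shortest path between distinct vertices $u$ and $v$, let $w^*$ be the weight of its heaviest edge, and let $\lambda=\min\{w^*,d(u,v)-w^*\}$. Then
\[
\delta(u,v)\le\max\bigl\{2d(u,v),\ (1+\eps)^4(d(u,v)+2\lambda)\bigr\}.
\]
In particular, $\delta(u,v)\le2(1+\eps)^4d(u,v)$.
\end{lemma}

\begin{proof}
We have $\delta_1\ge d$ by the triangle inequality, and $\delta_2\ge d_B\ge d$. Also $F_0\ge d$. Property (E1), together with $d_B\ge d$ and the symmetry of $d$, gives $F_1\ge d$ and then $F_2\ge d$. The diagonal remains zero by (E2). For the upper bound, we distinguish three cases.

\medskip\noindent\textbf{Case 1.} Some vertex $x$ of $\pi$ has $\rho(x)\le\lambda$.

Then some $s\in S$ has $d(x,s)\le\lambda$, and so $d(u,s)+d(s,v)\le d(u,v)+2\lambda$. Hence $\delta_1(u,v)\le(1+\eps)^2(d(u,v)+2\lambda)$.

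\medskip\noindent\textbf{Case 2.} Every vertex $x$ of $\pi$ has $\rho(x)>\lambda$, and $w^*\le d(u,v)/2$.

Here $\lambda=w^*$, so the endpoints of each edge of $\pi$ form a short pair. Thus $d_B(u,v)=d(u,v)$, and $\delta_2(u,v)\le2d(u,v)$.

\medskip\noindent\textbf{Case 3.} Every vertex $x$ of $\pi$ has $\rho(x)>\lambda$, and $w^*>d(u,v)/2$.

Let $\{x,y\}$ be the heaviest edge, with $x$ preceding $y$ on the way from $u$ to $v$. Put $a=d(u,x)$ and $b=d(y,v)$, so that $a+b=\lambda$. Either $y=v$, or $\{y,v\}$ is an edge of $B$ of weight $b$. In both cases, (E2) gives
\[
F_1(x,v)\le(1+\eps)^2(w^*+3b).
\]
Likewise, either $x=u$, or $\{x,u\}$ is an edge of $B$ of weight $a$. Applying (E2) to row $v$ of $F_1^{\mathsf T}$ gives
\[
F_2(v,u)\le(1+\eps)^2\bigl(F_1(x,v)+3a\bigr)\le(1+\eps)^4(w^*+3\lambda)=(1+\eps)^4(d(u,v)+2\lambda).
\]

The last claim of the lemma follows from $\lambda\le d(u,v)/2$.
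\end{proof}

\begin{lemma}\label{lem:time}
Let $K\le n^{1/3}$ be a power of two and let $Q=K^2$. With high probability, Algorithm~\ref{alg:main} can be implemented in $\Ot(n^2K)$ time, plus
\begin{itemize}
\item one computation of $(1+\eps)$-approximate distances from $\Ot(n/K^2)$ sources, and
\item three $(1+\eps)$-approximate distance products of inner dimension $\Ot(n/K^2)$.
\end{itemize}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:short} takes $\Ot(m+nK^4)$ time and gives $|S|=\Ot(n/K^2)$. Theorem~\ref{thm:bk} takes $\Ot(n^{3/2}K^2+n^2)$ time on $B$. Both bounds are $\Ot(n^2K)$. Computing $\delta_1$ requires the distances from $S$ and one product. For the extensions we apply Theorem~\ref{thm:ext} twice, with fresh randomness, so that the hubs of the second call are independent of $F_1$.
\end{proof}

\subsection{$(2+\eps)$-Approximate APSP}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
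If $r<1/3$, then $2+(1-r)/2>7/3$, and the claim follows from Theorem~\ref{thm:comb}, which is proved independently below. So let $r\ge1/3$. Let $K$ be the largest power of two not exceeding $n^{(1-r)/2}$. Then $K\le n^{1/3}$ and $n/K^2=O(n^r)$.

Run Algorithm~\ref{alg:main} with $Q=K^2$ and accuracy $\eps/10$. Since $(1+\eps/10)^4\le1+\eps/2$, Lemma~\ref{lem:main} gives
\begin{equation}\label{eq:refined}
\delta(u,v)\le\max\bigl\{2d(u,v),\ (1+\eps/2)(d(u,v)+2\lambda)\bigr\}\le(2+\eps)\,d(u,v).
\end{equation}
We compute the distances from $S$ by Theorem~\ref{thm:en} and the products by Theorem~\ref{thm:zwick}. All finite entries involved are integers of size at most $n^{O(1)}W$. The term $m^{1+o(1)}$ is absorbed by $n^{\omega(r)}$ under our convention. Lemma~\ref{lem:time} now gives the stated running time.

For the numerical bound, take $r=(3+\sqrt3)/6$, which satisfies $6r^2-6r+1=0$. By Theorem~\ref{thm:omega},
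\[
\omega(r)\le1+r+\frac1{4r}=2+\frac{1-r}{2}=2+\frac{3-\sqrt3}{12}<2.1057.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:small}]
Run the algorithm above with $\eps=1/(4W)$ and round the estimates down. Let $d=d(u,v)$ be finite. If $d\ge3W$, then $\lambda\le W\le d/3$. In this case $(1+\eps/2)(d+2\lambda)\le\frac98\cdot\frac53\,d<2d$, so~\eqref{eq:refined} gives stretch $2$. If $d<3W$, then~\eqref{eq:refined} gives $\delta(u,v)\le2d+\eps d<2d+1$, and the rounded estimate is at most $2d$.
\end{proof}

\subsection{Combinatorial $2$-Approximate APSP}

\begin{proof}[Proof of Theorem~\ref{thm:comb}]
Let $K$ be the largest power of two not exceeding $n^{1/3}$. Run Algorithm~\ref{alg:main} with $Q=K^2$ and $\eps=0$. By Lemma~\ref{lem:main}, the stretch is $2$.

We compute the distances from the $\Ot(n^{1/3})$ vertices of $S$ by Dijkstra's algorithm, and we evaluate the three distance products directly from the definition. Each of these steps takes $\Ot(n^{7/3})$ time. By Lemma~\ref{lem:time}, so does the rest of the algorithm. With $\eps=0$, the only operations applied to weights are additions and comparisons.
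\end{proof}

\subsection{Reduction to Weights $1$ and $2$}\label{sec:red}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
Let $\eps'=\eps/10$. Run Algorithm~\ref{alg:main} with $Q=\lceil\sqrt n\rceil$ and accuracy $\eps'$. By Lemma~\ref{lem:main}, the stretch is at most $2+\eps$. Computing $B$, $S$, and $\delta_2$ takes $\Ot(n^2)$ time w.h.p. Since $|S|=\Ot(\sqrt n)$ and $\omega(1/2)=2$, Theorems~\ref{thm:zwick} and~\ref{thm:en} yield $\delta_1$ in $O(n^{2+\eta}(1/\eps)^{O(1)}\log W)$ time. It remains to compute the two extensions with the assumed algorithm.

Let $F$ be the matrix to be extended. Its finite entries and the weights of $B$ are integers of size $O(nW)$; for the second extension, this follows from the construction below. Let $\Theta$ consist of $0$ and the numbers $\lfloor(1+\eps')^i\rfloor$ for $i\ge0$, up to the first one that bounds all these integers. Then $|\Theta|=O(\eps^{-1}\log(nW))$. Each such integer $x$ has some $\theta\in\Theta$ with $x\le\theta\le(1+\eps')x$.

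Initialize $F'=F$. For each pair $\theta,\tau\in\Theta$, build a graph on three copies $V_1,V_2,V_3$ of $V$, with the following edges:
\begin{itemize}
\item an edge $\{z_1,y_2\}$ of weight $2$ whenever $F(z,y)\le\theta$;
\item an edge $\{y_2,v_3\}$ of weight $1$ whenever $v\in\Gamma(y)$ and $\ell(y,v)\le\tau$.
\end{itemize}
Compute $\alpha$-approximate APSP in this graph. Whenever the estimate for $(z_1,v_3)$ is below $7$, update $F'(z,v)$ with $\theta+3\tau$.

To prove (E1), consider a path of length below $7$ from $z_1$ to $v_3$. It uses an odd number of edges of weight $2$, as these are exactly the edges between $V_1$ and the rest of the graph. It also uses at least one edge of weight $1$. So it has exactly one edge of weight $2$, namely its first edge $\{z_1,y_2\}$. The remaining edges alternate between $V_2$ and $V_3$, so their number is odd. It is at most four, and hence at most three. Therefore $F(z,y)+d_B(y,v)\le\theta+3\tau$.

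To prove (E2), let $v\in\Gamma(y)$ and let $F(z,y)$ be finite. Choose $\theta$ and $\tau$ by rounding $F(z,y)$ and $\ell(y,v)$ up to $\Theta$. In the corresponding graph, $z_1$ and $v_3$ are at distance $3$, so their estimate is at most $3\alpha<7$. Thus
\[
F'(z,v)\le\theta+3\tau\le(1+\eps')\bigl(F(z,y)+3\ell(y,v)\bigr).
\]

Hence $F'$ is a $(1+\eps')$-extension, and in particular a $(1+\eps')^2$-extension. The two extensions require $O(\eps^{-2}\log^2(nW))$ calls on graphs with $3n$ vertices, which gives the claimed time.
\end{proof}

\end{document}
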